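\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\q}{\mathbf{q}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\PH}{\mathrm{PH}}
\newcommand{\RPH}{\mathrm{RPH}}
\newcommand{\DNP}{\mathrm{DNP}}

\begin{document}
\title{Boolean witnesses in the real polynomial hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

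\begin{abstract}
We prove that the levels $\Sigma_k\R$ of the real polynomial hierarchy satisfy
$$\Sigma_{k+1}\R=\NP^{\Sigma_k\R}\qquad (k\ge 2),$$
so that an outer block of real variables can be replaced by polynomially many guessed bits.
It follows that the hierarchy collapses as soon as any two consecutive levels coincide, and that it equals the ordinary polynomial hierarchy relative to its own second level.
The analogous equality holds for Blum--Shub--Smale machines with real inputs.
The equality for $k=1$ is left open.

We also prove that each point of a finite set defined by an existential formula is the only solution of an $\exists\forall$ formula of polynomial size.
\end{abstract}
\maketitle

\section{Introduction}

The {\em real polynomial hierarchy} classifies problems by the number of quantifier alternations needed to state them over the real numbers.
Its first level is the class $\exists\R$, surveyed in \cite{SCM}.
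The higher levels are studied in \cite{BC, SS}.

\begin{definition}
A {\em term} is an integer polynomial given by a straight-line program with gates $+,-,\times$ and the constant $1$.
A {\em $\Sigma_k$ formula} has the form
$$\exists \y_1\,\forall \y_2\cdots Q\y_k\ \phi(\x,\y_1,\ldots,\y_k),$$
where the $k$ blocks of real variables alternate, and $\phi$ is a Boolean formula in sign conditions on terms.
A {\em $\Pi_k$ formula} is the negation of a $\Sigma_k$ formula.
The {\em size} of a formula is the total number of its gates, connectives and variables.
\end{definition}

\begin{definition}
The class $\Sigma_k\R$ consists of the languages that are polynomial time many-one reducible to the set of true $\Sigma_k$ sentences.
Their complements form $\Pi_k\R$, and $\RPH:=\bigcup_k\Sigma_k\R$.

The class $\Sigma^k_\R$ consists of the problems with real inputs that a Blum--Shub--Smale machine \cite{BCSS} reduces in polynomial time to deciding $\Phi(\x)$, given a $\Sigma_k$ formula $\Phi$ and a real vector $\x$.
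The class $\DNP_\R$ is defined by polynomial time machines of this kind that may guess bits, but not real numbers.
\end{definition}

\begin{remark}
By giving each gate its own variable in the last block, one can make all terms quadratic.
For the same reason $\phi$ may be an arithmetic network in the sense of \cite{GV15}.
Neither change affects the classes.
\end{remark}

The basic structural fact about the ordinary polynomial hierarchy $\PH=\bigcup_k\Sigma_k^p$ is the following.

\begin{proposition}[\cite{St, Wr}]\label{pr:SW}
The levels defined by alternating Boolean quantifiers satisfy $\Sigma^p_{k+1}=\NP^{\Sigma^p_k}$.
If two consecutive levels coincide, then all higher levels coincide with them.
\end{proposition}

In the absence of multiplication, real quantifiers behave like Boolean ones.

\begin{proposition}[\cite{So}]
Deciding $\Sigma_k$ sentences with linear terms is $\Sigma^p_k$-complete.
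\end{proposition}

Cucker and Koiran \cite{CK} proved the corresponding statement for additive machines with real inputs.
In both cases a witness has a short description that can be guessed.
With multiplication, a witness may be an algebraic point of exponential degree, and its usual encodings have exponential length.
The classical proof of collapse then breaks down.
After the outer block is removed, the remaining formula has real parameters, and a hypothesis about languages says nothing about it.

Schaefer and \v Stefankovi\v c \cite{SS} showed that the classes $\Sigma_k\R$ do not change when the quantifiers are bounded and the inequalities are strict.
Oracle separations between the levels are given in \cite{HMMP}.
To our knowledge, neither half of Proposition~\ref{pr:SW} was known at any level of $\RPH$.

Our main result, Theorem~\ref{th:main}, gives the first half for all $k\ge2$, with or without real inputs.
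Corollary~\ref{co:collapse} gives the second half at every level.
The proof rests on Theorem~\ref{th:names}, which provides short descriptions of the points of an exponentially large finite set.
We do not prove that $\Sigma_2\R=\NP^{\exists\R}$, nor that $\exists\R=\forall\R$ alone causes a collapse (see Remark~\ref{re:one}).

The method comes from Gabrielov and Vorobjov \cite{GV15}, who build on \cite{GV09, GVZ}.
They replace an arbitrary set by a compact one, using one more copy of its description than the dimension, with the copies taken at widely separated scales.
They then handle a projection by fibered products.
Both steps are cheap, and yield lower bounds for networks.
We use the same two steps for an upper bound: they confine a witness to a finite set whose definition has no alternation.

\section{Further properties of formulae}

Throughout, the number of quantifier blocks is bounded, and constants in $O(\cdot)$ may depend on this bound.
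A conjunction or disjunction of $\Sigma_k$ formulae is again a $\Sigma_k$ formula, after renaming variables, and the sizes add up.
An integer $e\ge 2$, or an $e$-th power, costs $O(\log e)$ gates.
Partial derivatives of terms have polynomial size.
We use standard facts about semi-algebraic sets (dimension, stratification, choice and Sard's theorem) as in \cite{BCR}.

\subsection{Separated scales}

\begin{proposition}[\cite{BPR}, Theorem 14.16]\label{pr:QE}
For each $k$ there is an integer $c$ with the following property.
Let $\Theta$ be a formula of size $L\ge2$ with at most $k$ blocks, and let $D=2^{L^c}$.
Then $\Theta$ is equivalent to a Boolean combination of sign conditions on at most $D$ polynomials, of degrees at most $D$, with integer coefficients of absolute value at most $2^D$.
\end{proposition}

We call $D$ the {\em bound} of $\Theta$.
Our algorithms compute $D$, but never the polynomials.

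\begin{lemma}\label{le:thin}
Let $\Theta(\x,\z)$ have bound $D$, and fix $\x$.
If $\{\z\mid\Theta(\x,\z)\}$ has empty interior, then it is covered by the zero sets of at most $D$ nonzero polynomials in $\z$ of degrees at most $D$.
If there are no variables $\x$, their coefficients are integers of absolute value at most $2^D$.
\end{lemma}

\begin{proof}
Substitute $\x$ into the polynomials of Proposition~\ref{pr:QE}, and discard those that become zero.
Off the zeros of the others, the truth value of $\Theta$ is locally constant.
\end{proof}

We say that a property holds {\em for $1\ll R_1\ll\cdots\ll R_s$} if it holds for all large $R_1$, all $R_2$ that are large enough in terms of $R_1$, and so on.

\begin{lemma}\label{le:scales}
Let $1\le s\le D$ and $N=4D^2$.
\begin{itemize}
\item[(i)] Let $\Theta(\x,R_1,\ldots,R_s)$ have bound $D$, and fix $\x$.
If $\Theta$ holds for $1\ll R_1\ll\cdots\ll R_s$, then $\Theta(\x,R,R^N,\ldots,R^{N^{s-1}})$ holds for all large $R$.
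\item[(ii)] Let $\rho_1\ge 2^N$ and $\rho_{i+1}\ge\rho_i^N$ for $i<s$.
No nonzero integer polynomial of degree at most $D$, with coefficients of absolute value at most $2^D$, vanishes at $(\rho_1,\ldots,\rho_s)$.
\end{itemize}
\end{lemma}

\begin{proof}
Order monomials lexicographically, comparing the exponents of the last variable first.

(i) For $1\ll R_1\ll\cdots\ll R_s$, a nonzero polynomial has the sign of its leading coefficient.
Since $N>D$, the substitution sends the monomials of degree at most $D$ to distinct powers of $R$, preserving their order.
So for large $R$ it gives the same signs to all the polynomials of Proposition~\ref{pr:QE}.

(ii) Compare the leading monomial with another one, and let $i$ be the last index at which their exponents differ.
With $\rho_0:=1$, their ratio is at least $\rho_i/\rho_{i-1}^D\ge\rho_i^{1-D/N}\ge2^{N-D}$.
There are at most $2^{D^2}$ monomials, and $N-D>D^2+D$.
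Hence the leading term dominates the sum of the others.
\end{proof}

\subsection{Min-max expressions}

\begin{definition}
An {\em expression} is built from terms by change of sign, by $\max$ and $\min$ of two expressions, and by the operations $\max_{|\y|\le1}$ and $\min_{|\y|\le1}$ over Euclidean unit balls.
Its {\em depth} is the largest number of nested operations of the last kind.
Its size is defined as for formulae.
\end{definition}

All our expressions have bounded depth.
An expression defines a locally Lipschitz semi-algebraic function $g$.
We write $\partial g(\z)$ for its generalized gradient, and use the following facts.

\begin{proposition}[\cite{Cl}, Sections 2.1--2.5]\label{pr:Clarke}
Let $g,g_1,g_2$ be locally Lipschitz functions on $\R^n$.
\begin{itemize}
\item[(i)] The set $\partial g(\z)$ is the convex hull of the limits of $\nabla g(\z_j)$ as $\z_j\to\z$, where the $\z_j$ may be required to avoid any given null set.
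The map $\partial g$ is locally bounded and has closed graph.
\item[(ii)] We have $\partial(-g)=-\partial g$, and $\partial(g+f)=\partial g+\nabla f$ wherever $f$ is $C^1$.
\item[(iii)] If $g=\max(g_1,g_2)$, then $\partial g(\z)$ lies in the convex hull of those $\partial g_i(\z)$ for which $g_i(\z)=g(\z)$.
\item[(iv)] If the restriction of $g$ to a closed convex set has a local maximum at $\z$, then $\partial g(\z)$ meets the outer normal cone of this set at $\z$.
\end{itemize}
\end{proposition}

\section{Topological tools}

\subsection{Approximation at several scales}

The set $T_m(S)$ of \cite{GV09, GV15} is a union of $m+1$ compact approximations to $S$.
We need a dual statement about intersections.

\begin{lemma}\label{le:telescope}
Let $B\subset\R^m$ be a compact semi-algebraic set with $\dim B\le d$.
Let $\{Z_R\}_{R>0}$ be a semi-algebraic family of closed sets, such that each point of $B$ lies outside $Z_R$ for all large $R$.
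Then
$$B\cap Z_{R_0}\cap\cdots\cap Z_{R_d}=\emptyset\qquad\text{for } 1\ll R_0\ll\cdots\ll R_d.$$
\end{lemma}

\begin{proof}
We use induction on $d$, starting from $d=-1$, when $B$ is empty.
Let $C_a$ be the closure of $\bigcup_{R>a}(B\cap Z_R)$, and let $B':=\bigcap_{a>0}C_a$.
This set is compact and semi-algebraic.

The function $\gamma(\y):=\sup(\{0\}\cup\{R\mid\y\in Z_R\})$ is finite and semi-algebraic on $B$.
Near a point of continuity it is bounded, so such a point is not in $B'$.
The points of discontinuity form a set of dimension less than $d$.
Hence $\dim B'\le d-1$.

By the inductive hypothesis, for $1\ll R_0\ll\cdots\ll R_{d-1}$ the compact set $K:=B\cap Z_{R_0}\cap\cdots\cap Z_{R_{d-1}}$ misses $B'$.
It therefore misses one of the nested compact sets $C_a$.
So $K\cap Z_{R_d}=\emptyset$ for all $R_d>a$.
\end{proof}

The next normal form is of the same kind as the one obtained for sentences in \cite{SS}.

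\begin{proposition}\label{pr:approx}
From a $\Sigma_k$ or $\Pi_k$ formula $\psi(\x)$ one can compute in polynomial time an expression $g(\x,R)$ of depth $k$ with the following properties.
\begin{itemize}
\item[(i)] Fix $\x$. For all large $R$, we have $g(\x,R)>0$ if $\psi(\x)$ holds, and $g(\x,R)<0$ otherwise.
\item[(ii)] The conditions $g>0$ and $g<0$ are expressed by formulae, computable in polynomial time, with the same patterns of blocks as $\psi$ and $\neg\psi$ respectively.
\item[(iii)] If $\psi$ is a $\Sigma_k$ formula with $k\ge1$, then $g=\max_{|\y|\le1}h(\x,\y,R)$, where $h>0$ is expressed by a $\Pi_{k-1}$ formula computable in polynomial time.
\end{itemize}
\end{proposition}

\begin{proof}
Let $k=0$.
Write all atoms in the form $f>0$, replacing $f=0$ by $\neg(f^2>0)$.
Then replace $f>0$ by $Rf-1$, and $\neg,\land,\lor$ by change of sign, $\min$, $\max$.
Properties (i) and (ii) are clear.

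For the inductive step, negation reduces us to $\psi=\exists\y\,\theta(\x,\y)$, with $\y\in\R^m$.
Let $g_\theta$ be the expression for $\theta$, and put
$$\widetilde g(\x,S,R_0,\ldots,R_m):=\max_{|\y|\le1}\ \min_{0\le j\le m}g_\theta(\x,S\y,R_j).$$
Fix $\x$.
We claim that $\widetilde g$ has the sign required in (i) for $1\ll S\ll R_0\ll\cdots\ll R_m$.

If $\theta(\x,\y^*)$ holds and $S>|\y^*|$, take $\y=\y^*/S$.
Then all $m+1$ values of $g_\theta$ are positive once the $R_j$ are large.
If $\psi(\x)$ is false, fix $S$, and apply Lemma~\ref{le:telescope} to the unit ball and the sets $Z_R=\{\y\mid g_\theta(\x,S\y,R)\ge0\}$.
The inner minimum is then negative on the whole ball, so its maximum is negative.
This proves the claim.

By compactness, $\widetilde g>0$ is equivalent to
$$\exists\y\ \Big(|\y|^2\le1\land\bigwedge_j g_\theta(\x,S\y,R_j)>0\Big),$$
and $\widetilde g<0$ is expressed dually.
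Apply Lemma~\ref{le:scales}(i) to these two formulae, with a common bound $D$, and substitute $S=R$, $R_j=R^{N^{j+1}}$.
The resulting expression $g$ satisfies (i)--(iii).
The exponents have polynomially many bits, so each of the $k$ steps increases the size polynomially.
\end{proof}

\begin{example}
One scale is not enough.
The sentence $\exists y\,(2y>0\land\neg(y>0))$ is false, but $\min(2Ry-1,\,1-Ry)$ is positive for $1/(2R)<y<1/R$, however large $R$ is.
The intervals for two scales with $R_1>2R_0$ have disjoint closures.
\end{example}

\subsection{Fibered products and critical points}

Fibered products describe the topology of a projection in \cite{GVZ, GV15}, and fibered joins remove quantifiers in \cite{BZ}.
We use a weighted form of these constructions to turn an expression into a single polynomial.
The following notion is modelled on the generating families of symplectic geometry.

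\begin{definition}
A term $G(\z,\uu)$ {\em generates} $g(\z)$ if, for every $\z$ and every $\p\in\partial g(\z)$, there is a real vector $\uu$ with
$$G(\z,\uu)=g(\z),\qquad\nabla_\uu G(\z,\uu)=0,\qquad\nabla_\z G(\z,\uu)=\p.$$
If $g$ and $G$ contain further variables, these are treated as constants, and the condition is required for all their values.
\end{definition}

\begin{proposition}\label{pr:gen}
From an expression $g$ of bounded depth, and a choice of variables $\z$, one can compute in polynomial time a term that generates $g$.
\end{proposition}

\begin{proof}
For terms $G_1,\ldots,G_r$, and new variables $\lambda,s_1,\ldots,s_r$, define
$$J(G_1,\ldots,G_r):=\lambda+\sum_{i=1}^r s_i^2\,\big(G_i(\z,\uu_i)-\lambda\big),$$
where the vectors $\uu_i$ have no variables in common.
Let $\alpha_i\ge0$ have sum $1$.
Suppose that $G_i=v$, $\nabla_{\uu_i}G_i=0$ and $\nabla_\z G_i=\p_i$ whenever $\alpha_i>0$.
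Setting $s_i=\sqrt{\alpha_i}$ and $\lambda=v$, we get
\begin{equation}\label{eq:join}
J=v,\qquad\nabla_{\lambda,s,\uu_1,\ldots,\uu_r}J=0,\qquad\nabla_\z J=\sum_i\alpha_i\p_i.
\end{equation}

We now follow the structure of $g$.
A term generates itself.
If $G$ generates $g$, then $-G$ generates $-g$.
If $G_i$ generates $g_i$, then $J(G_1,G_2)$ generates $\max(g_1,g_2)$, by (\ref{eq:join}), Proposition~\ref{pr:Clarke}(iii) and the convexity of $\partial g_i(\z)$.
Minima reduce to maxima by change of sign.

It remains to treat $g(\z)=\max_{|\y|\le1}h(\z,\y)$, where $\z\in\R^n$, and $H(\z,\y,\uu)$ generates $h$ with respect to $(\z,\y)$.
Let $E(\z)$ be the set of all $\p$ such that $(\p,\q)\in\partial h(\z,\y)$ for some maximizer $\y$, and some $\q$ in the normal cone of the ball at $\y$.
We claim that
\begin{equation}\label{eq:conv}
\partial g(\z)\subset{\rm conv}\,E(\z).
\end{equation}

Being semi-algebraic, $g$ is $C^1$ on an open set whose complement is null.
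Let $\z$ lie in this set, and let $\y$ be a maximizer.
The restriction of $h-g$ to $\R^n\times\{|\y|\le1\}$ has a maximum at $(\z,\y)$.
By Proposition~\ref{pr:Clarke}(ii) and (iv), we get $\nabla g(\z)\in E(\z)$.
The graph of $E$ is closed, since the ball is compact and $\partial h$ is locally bounded with closed graph.
Now Proposition~\ref{pr:Clarke}(i) gives (\ref{eq:conv}).

Put
$$H':=H(\z,\y,\uu)+\mu\,(1-|\y|^2-\sigma^2).$$
Let $\p\in E(\z)$, with $\y$ and $\q$ as above.
Then $\q=2\mu\y$ for some $\mu$ that vanishes if $|\y|<1$.
Take $\sigma=\sqrt{1-|\y|^2}$, and the vector $\uu$ corresponding to $(\p,\q)$.
At this point
$$H'=g(\z),\qquad\nabla_{\y,\uu,\mu,\sigma}H'=0,\qquad\nabla_\z H'=\p.$$
By (\ref{eq:join}), (\ref{eq:conv}) and Carath\'eodory's theorem, the term $J(H',\ldots,H')$ with $n+1$ copies generates $g$.

In the first three cases the sizes add up, apart from a constant.
The last case multiplies the size by $O(n)$, and it is nested a bounded number of times.
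\end{proof}

\section{Boolean witnesses}

\begin{theorem}\label{th:names}
Let $\alpha(\x,\y)$ be an existential formula of size $L$.
Let $\x\in\R^n$ be such that $A=\{\y\mid\alpha(\x,\y)\}$ is finite.
Then each point of $A$ is the only solution $\y$ of some $\Sigma_2$ formula $\nu(\x,\y)$ of size $L^{O(1)}$.
\end{theorem}

The formula $\nu$ depends on the point and on $\x$.
It contains no real constants, so it is a string of polynomially many bits.
The proof needs two elementary lemmas.

\begin{lemma}\label{le:gap}
Let $F\subset\R$ have at most $2^q$ points.
Let $b\in F$, $\delta>0$ and $\delta/4\le\theta\le\delta/2$.
Then there is an integer $j$, $0\le j\le2^{q+3}$, such that, for $I=[j\theta,(j+1)\theta]$, the set $F$ meets $b+I$ and misses $b+\delta+I$.
\end{lemma}

\begin{proof}
Let $c$ be the least point of $F$ with $c\ge b$ and $F\cap(c,c+2\delta]=\emptyset$.
Between $b$ and $c$ the gaps of $F$ are at most $2\delta$, so $c-b\le2^{q+1}\delta$.
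Take $j=\lfloor(c-b)/\theta\rfloor$.
Then $c\in b+I$, while $b+\delta+I\subset[c+\delta/2,\,c+3\delta/2]$.
\end{proof}

In the next lemma all formulae may contain the fixed parameters $\x$.
The greedy choice in its proof resembles the arch factorization of words \cite{He}.

\begin{lemma}\label{le:chain}
Let $E\subset\R$ have at most $2^q$ points, $q\ge1$, and be defined by a $\Sigma_2$ formula of size at most $K$.
Call a property of a real number a {\em test} if both it and its negation are expressed by $\Sigma_2$ formulae of size at most $K$.
Suppose that for any two distinct points of $E$ some test holds at exactly one of them.
Then each $a\in E$ is the only solution of a $\Sigma_2$ formula of size $O(q^2K)$.
\end{lemma}

\begin{proof}
Intervals in this proof are intervals of $E$.
A {\em pattern} is a conjunction of at most $q$ tests.
The empty conjunction is allowed.

Put $b_0=-\infty$, and suppose that $b_{i-1}<a$.
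For each pattern that has a solution in $(b_{i-1},a]$, take its least solution there.
Let $b_i$ be the largest of these points, and let $P_i$ be a pattern that produces it.
Then:
\begin{itemize}
\item[(a)] $b_i$ is the least solution of $P_i$ in $E$ above $b_{i-1}$;
\item[(b)] each pattern with a solution in $(b_{i-1},a]$ has one in $(b_{i-1},b_i]$.
\end{itemize}
The process ends with $b_\ell=a$.
We show that $\ell\le q+1$.

Suppose that $\ell\ge q+2$.
For $j=0,\ldots,q+1$ we construct $2^j$ pairwise incompatible conjunctions of $j$ tests, each having a solution in $(b_{\ell-1-j},a]$.
For $j=0$, take the empty conjunction.
Let $j\le q$, put $i=\ell-1-j\ge1$, and let $P$ be one of the conjunctions for $j$.
It is a pattern with a solution in $(b_i,a]$.
By (b), it has another solution in $(b_{i-1},b_i]$.
If the test $T$ separates these two points, then both $P\land T$ and $P\land\neg T$ have solutions in $(b_{i-1},a]$.
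This completes the step.
For $j=q+1$ we obtain $2^{q+1}$ distinct points of $E$, a contradiction.

Now consider the formula
$$\exists y_1\cdots\exists y_\ell\ \Big(y_1<\cdots<y_\ell=y\ \land\ \bigwedge_{i=1}^\ell\big(y_i\in E\land P_i(y_i)\big)\Big).$$
It holds for $y=a$.
By (a) and induction, any witnesses satisfy $y_i\ge b_i$, so the formula implies $y\ge a$.
Reversing the order, we get a formula that holds for $y=a$ and implies $y\le a$.
The conjunction of the two is the required formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:names}]
By treating each coordinate projection separately, we may assume that $A\subset\R$.
Call a number {\em named} if it is the only solution of a $\Sigma_2$ formula of size $L^{O(1)}$ with parameters $\x$.
An existential condition involving a named number $\theta$ is a test, for some $K=L^{O(1)}$.
Indeed, both the condition and its negation can be written as $\exists\theta\,(\nu_\theta\land\cdots)$, where $\nu_\theta$ is the name of $\theta$.

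Let $\Delta$ consist of $1$ and the positive differences of points of $A$.
Let $Q$ be the set of ratios of elements of $\Delta$.
Both sets have existential definitions of size $O(L)$.
By Lemma~\ref{le:thin}, there is $q=L^{O(1)}$ with $|A|,|\Delta|\le2^q$.
We name numbers in three steps, each of which increases sizes polynomially.

\medskip
\noindent{\bf Step 1: the orders of magnitude in $Q$.}
Write $A(\x')$ and $Q(\x')$ for the sets obtained from another parameter $\x'$.
Consider
$$W:=\{(\rho_1,\ldots,\rho_{n+1})\mid\exists\x'\ (A(\x')\text{ is finite and all }\rho_i\in Q(\x'))\}.$$
It is a projection of a semi-algebraic set with finite fibers over $\R^n$, so $\dim W\le n$.
A semi-algebraic set is finite exactly when all its points are isolated.
Hence $W$ is defined without parameters, by a formula of size $L^{O(1)}$ with a bounded number of blocks.
Let $D$ be its bound, and let $N=4D^2$.

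Put $\beta_0=2$, and let $\beta_{i+1}$ be the least element of $Q$ greater than $\beta_i^N$, as long as there is one.
By Lemmas~\ref{le:thin} and~\ref{le:scales}(ii), the point $(\beta_1,\ldots,\beta_{n+1})$ cannot lie in $W$.
So the sequence ends with some $\beta_r$, where $r\le n$.
The whole sequence is defined by $\beta_0=2$ and the $r$ conditions
$$\beta_{i+1}\in Q\ \land\ \beta_{i+1}>\beta_i^N\ \land\ \forall\rho\,\big((\rho\in Q\land\rho>\beta_i^N)\to\rho\ge\beta_{i+1}\big).$$
Therefore each $\beta_i$ is named.
By construction, each $\rho\in Q$ with $\rho\ge2$ lies in one of the intervals $[\beta_i,\beta_i^N]$.

\medskip
\noindent{\bf Step 2: the differences, up to a constant factor.}
The set
$$\Delta^*:=\{\delta\in\Delta\mid\Delta\cap(\delta,2\delta]=\emptyset\}$$
has a $\Sigma_2$ definition.
Let $\delta<\delta'$ be two of its elements.
Then $\rho:=\delta'/\delta>2$, so $\beta_i\le\rho\le\beta_i^N$ for some $i$.
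The integer $e=\lceil\log\rho/\log\beta_i\rceil$ is at most $N$, and
$$\tfrac14\log\rho\le\tfrac e4\log\beta_i\le\tfrac12\log\rho.$$
Apply Lemma~\ref{le:gap} to the set $\log\Delta$, the point $\log\delta$ and the shift $\log\rho$.
For some $j\le2^{q+3}$, the test
$$\exists z\in\Delta\ \big(\beta_i^{ej}y^4\le z^4\le\beta_i^{e(j+1)}y^4\big)$$
holds for $y=\delta$ and fails for $y=\delta'$.
Its exponents have $L^{O(1)}$ bits.
By Lemma~\ref{le:chain}, all elements of $\Delta^*$ are named.

Now let $\delta\in\Delta$, and let $\delta^*$ be the least element of $\Delta^*$ with $\delta^*\ge\delta$.
Between $\delta$ and $\delta^*$, consecutive elements of $\Delta$ have ratio at most $2$.
So $\delta^*\le2^{2^q}\delta$, and there is a positive integer $e\le2^q+1$ for which $\theta:=2^{-e}\delta^*$ lies in $[\delta/4,\delta/2]$.
This number $\theta$ is named.

\medskip
\noindent{\bf Step 3: the points.}
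Let $b<b'$ be points of $A$, and take the named number $\theta$ of Step~2 for $\delta=b'-b$.
By Lemma~\ref{le:gap}, for some $j\le2^{q+3}$ the test
$$\exists z\in A\ \big(j\theta\le z-y\le(j+1)\theta\big)$$
separates $b$ from $b'$.
By Lemma~\ref{le:chain}, all points of $A$ are named.
\end{proof}

\begin{theorem}\label{th:main}
For every $k\ge2$,
$$\Sigma_{k+1}\R=\NP^{\Sigma_k\R}\qquad\text{and}\qquad\Sigma^{k+1}_\R=\DNP_\R^{\Sigma^k_\R}.$$
\end{theorem}

Two more lemmas are needed.
The first certifies that the parameter $R$ of Proposition~\ref{pr:approx} is large enough.
The second confines a witness to a finite set.

\begin{lemma}\label{le:threshold}
From an expression $w(\x,R)$ one can compute in polynomial time an existential formula that defines, for each $\x$, a nonempty finite set $T_\x\subset\R$ with the following property.
If $w(\x,R)\ne0$ for all large $R$, then $w(\x,R)\neq0$ for all $R\ge\max T_\x$.
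\end{lemma}

\begin{proof}
Let $L$ be the size of $w$, and let $G(\x,R,\uu)$ generate $w$ with respect to $R$.
Let $D$ be the bound of the formula defining
$$C_\x:=\{(R,v)\mid\exists\uu\ (\nabla_\uu G=0\land G=v)\}.$$
Put $N=D+2^L+1$, and
$$T_\x:=\{1\}\cup\Big\{R\ge1\ \Big|\ \exists\uu\ \Big(\nabla_\uu G=0\land G\ne0\land R\,\frac{\partial G}{\partial R}=NG\Big)\Big\}.$$
From now on $\x$ is fixed.

Suppose that $T_\x$ is infinite.
Then on some interval there is a $C^1$ choice $\uu(R)$ of witnesses.
The function $v(R)=G(\x,R,\uu(R))$ satisfies $Rv'=Nv$, so $v=aR^N$ with $a\ne0$.
By Sard's theorem, $C_\x$ has finite fibers over the $R$-axis, and hence empty interior.
By Lemma~\ref{le:thin}, some nonzero polynomial $P$ of degree at most $D$ satisfies $P(R,aR^N)\equiv0$.
This is impossible, because $N>D$.
So $T_\x$ is finite.

Suppose now that $w\ne0$ for large $R$, and that $w$ has a zero in $[1,\infty)$.
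Let $R^*$ be the largest one.
All terms in $w$ have degree at most $2^L$, so $|w|R^{-N}\to0$ as $R\to\infty$.
Hence $|w|R^{-N}$ attains a positive maximum on $[R^*,\infty)$, at some $R_1>R^*$.
The function $w(R)-w(R_1)(R/R_1)^N$ has a local extremum at $R_1$.
By Proposition~\ref{pr:Clarke}, $Nw(R_1)/R_1\in\partial w(R_1)$.
Since $G$ generates $w$, we get $R_1\in T_\x$.
Thus $\max T_\x>R^*$.
\end{proof}

\begin{lemma}\label{le:finite}
Let $g(\x,\y)$ be an expression of size $L$.
Let $\x$ be such that $U=\{\y\in\R^m\mid g(\x,\y)>0\}$ is nonempty and bounded.
Then some existential formula $\alpha(\x,\y)$ of size $L^{O(1)}$ defines, for this $\x$, a finite set that meets $U$.
\end{lemma}

\begin{proof}
We omit $\x$ from the notation.
Let $G(\y,\uu)$ generate $g$.
For $\cc\in\R^m$, put
$$A_\cc:=\{\y\mid\exists\uu\ (\nabla_\uu G=0\land G>0\land\nabla_\y G=G\,\cc)\}.$$
The function $g(\y)e^{-\langle\cc,\y\rangle}$ attains its maximum at some $\y_0\in U$.
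Then $g(\y)-g(\y_0)e^{\langle\cc,\y-\y_0\rangle}$ also has a maximum at $\y_0$, so $g(\y_0)\cc\in\partial g(\y_0)$.
Hence $A_\cc$ meets $U$ for every $\cc$.

Partition $\{\nabla_\uu G=0,\ G>0\}$ into finitely many smooth semi-algebraic manifolds $M$.
On each of them consider the map $\kappa=\nabla_\y G/G$ to $\R^m$.
On $M$ we have $d\log G=\sum_i\kappa_i\,dy_i$, and therefore
$$\sum_id\kappa_i\wedge dy_i=0.$$
Let $\cc$ be a regular value of $\kappa$ on every $M$, and let $\xi$ be tangent to $\kappa^{-1}(\cc)$.
Then $\sum_id\kappa_i(\eta)\,dy_i(\xi)=0$ for all tangent vectors $\eta$ of $M$ at the same point.
Since $d\kappa$ is surjective there, $d\y(\xi)=0$.
So $\y$ is constant on each of the finitely many components of $\kappa^{-1}(\cc)$, and $A_\cc$ is finite.

By Sard's theorem, the set of $\cc$ for which $A_\cc$ is infinite has empty interior.
It is defined by a formula of size $L^{O(1)}$ with three blocks, saying that $A_\cc$ has a non-isolated point.
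Let $D$ be the bound of this formula.
By Lemma~\ref{le:thin}, the set lies in the zero set of a nonzero polynomial of degree at most $D^2$.
It therefore misses some $\cc\in\{0,1,\ldots,D^2\}^m$.
The formula defining this $A_\cc$ is the required one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\Phi(\x)$ be a $\Sigma_{k+1}$ formula of size $L$.
For the first equality there are no variables $\x$.
Proposition~\ref{pr:approx} gives an expression
$$w(\x,R)=\max_{|\y|\le1}h(\x,\y,R)$$
whose sign, for large $R$, is the truth value of $\Phi(\x)$.
The condition $h>0$ is a $\Pi_k$ formula.
With $T_\x$ from Lemma~\ref{le:threshold}, put
$$\Gamma(\x,R,\y):=\ \forall R'\,(R'\in T_\x\to R'\le R)\ \land\ |\y|^2<1\ \land\ h(\x,\y,R)>0.$$
This is a $\Pi_k$ formula, computable in polynomial time.

The algorithm guesses a $\Sigma_2$ formula $\nu(\x,R,\y)$ of size $L^{O(1)}$, and submits two queries:
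\begin{equation}\label{eq:queries}
\exists R\,\exists\y\ \nu\qquad\text{and}\qquad\exists R\,\exists\y\ (\nu\land\neg\Gamma).
\end{equation}
Both are $\Sigma_k$ formulae, because $k\ge2$.
It accepts if the first is true and the second is false.

Suppose that the algorithm accepts.
Then $\Gamma$ has a solution $(R,\y)$, so $w(\x,R)>0$ and $R\ge\max T_\x$.
By Lemma~\ref{le:threshold} and continuity, $w$ stays positive on $[R,\infty)$.
Hence $\Phi(\x)$ is true.

Conversely, suppose that $\Phi(\x)$ is true, and let $R_0=\max T_\x$.
Then $w(\x,R_0)>0$.
By continuity of $h$, the expression $\min(h,\,1-|\y|^2)$ with $R=R_0$ is positive on a nonempty bounded set $U$.
Apply Lemma~\ref{le:finite} and Theorem~\ref{th:names}, with parameters $(\x,R_0)$.
Some $\y_0\in U$ is the only solution of a $\Sigma_2$ formula $\nu_0(\x,R_0,\y)$ of size $L^{O(1)}$.
The $\Sigma_2$ formula
$$\nu:=\ R\in T_\x\ \land\ \forall R'\,(R'\in T_\x\to R'\le R)\ \land\ \nu_0(\x,R,\y)$$
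has the single solution $(R_0,\y_0)$, which satisfies $\Gamma$.
With this guess the algorithm accepts.
This proves both inclusions from left to right.

The opposite inclusions are standard.
For each $L$ there is a $\Sigma_k$ formula $V_L$, computable in time $L^{O(1)}$, which holds on a vector of bits exactly when it encodes a true $\Sigma_k$ sentence of size at most $L$.
To build it, pad every block to $L$ variables, and evaluate the encoded matrix using one more variable per gate in the last block.
An accepting computation with oracle can now be guessed by existential variables.
Its positive answers are checked by $V_L$, and its negative answers by $\neg V_L$.
The result is a $\Sigma_{k+1}$ sentence.
The same argument applies to machines with real inputs; see \cite[Chapter 21]{BCSS}.
\end{proof}

\begin{remark}\label{re:one}
The hypothesis $k\ge2$ is used only in (\ref{eq:queries}).
It is needed there because names contain negated existential conditions, and so are $\Sigma_2$ formulae.
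Existential names in Theorem~\ref{th:names} would give $\Sigma_2\R=\NP^{\exists\R}$, but we do not know whether they exist.
The gap between a Boolean and a real outer block at the second level also appears in the work of Blanc and Hansen \cite{BH} on evolutionarily stable strategies.
\end{remark}

\section{Application}

We now deduce the collapse property of the real polynomial hierarchy.

\begin{corollary}\label{co:collapse}
We have $\RPH=\Sigma_k\R$ in each of the following cases:
\begin{itemize}
\item[(i)] $\Sigma_k\R=\Pi_k\R$, where $k\ge2$;
\item[(ii)] $\Sigma_k\R=\Sigma_{k+1}\R$, where $k\ge1$.
\end{itemize}
\end{corollary}

\begin{proof}
(i) By hypothesis, a polynomial time reduction turns each negative answer of a $\Sigma_k\R$ oracle into a positive answer to another query.
The last paragraph of the proof of Theorem~\ref{th:main} then uses only $V_L$, and produces a $\Sigma_k$ sentence.
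Thus $\NP^{\Sigma_k\R}=\Sigma_k\R$.
By Theorem~\ref{th:main} and induction, $\Sigma_j\R=\Sigma_k\R$ for all $j\ge k$.

(ii) We have $\Pi_k\R\subset\Sigma_{k+1}\R=\Sigma_k\R$, so $\Sigma_k\R$ is closed under complement.
Hence $\Sigma_{k+1}\R=\Pi_{k+1}\R$, and (i) applies to $k+1$.
\end{proof}

Theorem~\ref{th:main} also reduces upper bounds for the whole hierarchy to upper bounds for two quantifier blocks.
Let ${\rm C}_1{\rm P}={\rm PP}$ and ${\rm C}_{j+1}{\rm P}={\rm PP}^{{\rm C}_j{\rm P}}$ be the levels of the counting hierarchy.
Several problems of algebraic geometry have recently been placed in that hierarchy; see \cite{AGOS}.

\begin{corollary}
For every $k\ge1$ we have $\Sigma_{k+2}\R=(\Sigma^p_k)^{\Sigma_2\R}$.
Consequently,
$$\RPH=\PH^{\Sigma_2\R}\subset{\rm P}^{{\rm PP}^{\Sigma_2\R}}.$$
In particular, $\Sigma_2\R\subset\PH$ implies $\RPH=\PH$, and $\Sigma_2\R\subset{\rm C}_j{\rm P}$ implies $\RPH\subset{\rm C}_{j+2}{\rm P}$.
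\end{corollary}

\begin{proof}
The equalities follow by iterating Theorem~\ref{th:main}.
The inclusion is Toda's theorem \cite{To}, which holds relative to every oracle.
For the last two statements, take as the oracle the set of true $\Sigma_2$ sentences.
\end{proof}

\end{document}
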